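# Universality of Level Lines for the Ginzburg-Landau $\nabla\phi$ Interface Model with a Non-Convex Potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar gradient field with Hamiltonian $\sum_{x\sim y}V(\phi_x-\phi_y)$, where $V$ is an even single-well potential which is uniformly convex at infinity. The potential may be arbitrarily far from convex, and the model may have several phases. We prove that in every ergodic zero-tilt phase the level sets, at all heights, have a scaling limit in the sense of quad crossings. The limit is a function of the limiting Gaussian free field, and this function depends neither on $V$ nor on the phase. When the phase is unique, the chordal zero contour in a Jordan domain converges uniformly to $SLE(4)$. The main step is a new proof of the height gap, which identifies it as a percolation threshold.

## 1. Introduction

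This article concerns the random surface $\phi\colon\mathbb Z^2\to\mathbb R$ with formal Hamiltonian $H(\phi)=\sum_eV(\nabla\phi(e))$. Throughout, $V\in C^2(\mathbb R)$ satisfies:

1. $V(s)=V(-s)$ (symmetry),
2. $V''(0)>0$, and $V'(s)>0$ for $s>0$ (single well),
3. outside a compact set, $V''$ lies between two positive constants (convexity at infinity).

These conditions are preserved by $V\mapsto\beta V$, so the temperature is arbitrary.

For uniformly convex $V$, the Gibbs states were classified in [FS]. Convergence to the Gaussian free field (GFF) was proved in [NS, GOS] in infinite volume and by Miller [M1] in bounded domains. Without convexity the picture changes: Biskup and Kotecký [BK] found potentials satisfying 1–3 which have two distinct zero-tilt phases. GFF limits are nevertheless known for Gaussian mixtures [BS], in perturbative regimes [CD], and for the class recently treated by Buchholz, Cotar and Schweiger [BCS].

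Convergence of linear functionals does not determine the level sets, which are sensitive to the field at the lattice scale. Schramm and Sheffield [SS1] proved that the zero contour of the discrete GFF converges to $SLE(4)$. Sheffield [Sh, Problem 10.1.3] conjectured that the level sets have the same limit for all convex potentials in a rough phase. The chordal contour is treated in [M2] for uniformly convex $V$ with Lipschitz $V''$, and in [OA] for uniform Lipschitz functions on the triangular lattice. We know of no earlier result of this kind for a non-convex potential.

### 1.1. Main Results

We add the north-east diagonals to $\mathbb Z^2$ and extend $\phi$ affinely to the resulting triangles. The GFF is normalized to have covariance $(-\Delta)^{-1}$, and $\lambda=\sqrt{\pi/8}$. A *phase* is a shift-ergodic gradient Gibbs measure with finite second moments and zero tilt.

Given a smooth embedding $F$ of $[-2,2]^2$ in the plane, consider the quads
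$$Q_s=F\big([-1-s,1+s]\times[-1+s,1-s]\big),\qquad 0<s<1.$$
The *crossing height* $T(\phi;Q_s)$ is the supremum of those $t$ for which $\{\phi>t\}$ joins the left and right sides of $Q_s$ inside $Q_s$. Fix $f_0\in C_c^\infty$ with integral one, and let $h$ be the whole-plane GFF with $h(f_0)=0$.

**Theorem 1.1 (Universality of level sets).** *For every $F$ there are a countable set $N\subset(0,1)$ and measurable functions $\mathcal T_s$, $s\notin N$, with the following property. Let $V$ satisfy 1–3 and let $\phi$ be sampled from any phase of $V$. There are $\sigma>0$ and an invertible matrix $A$ such that the fields $\phi_n(z)=\sigma^{-1}\phi(nAz)$, with additive constant fixed by $\phi_n(f_0)=0$, satisfy*
$$\big(\phi_n,\,T(\phi_n;Q_s)\big)\longrightarrow\big(h,\,\mathcal T_s(h)\big)\quad\text{in law, for all } s\notin N.$$

Since the limit is a function of $h$, the convergence holds jointly for any finite family of quads. In particular, the level sets of every phase have the same crossing limit as those of the discrete GFF.

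Next let $D$ be a Jordan domain with two marked boundary points. Let $D_n$ be bounded by a simple cycle of $\mathbb Z^2$ without chords and with two marked edges. Assume that these marked cycles, scaled by $1/n$, converge uniformly to the marked curve $\partial D$.

**Theorem 1.2 (Convergence to $SLE(4)$).** *Suppose that $V$ satisfies 1–3 and has only one phase. Then $A$ may be taken to be the identity. Give $\phi$ the boundary values $\sigma\lambda$ and $-\sigma\lambda$ on the two arcs of $\partial D_n$, and let $\gamma_n$ be the zero contour joining the marked edges. Then $\gamma_n/n$ converges in law to chordal $SLE(4)$ in $D$, uniformly modulo reparameterization. Jointly, $\phi/\sigma$ converges to the GFF of which this curve is the level line.*

The phase is unique for uniformly convex $V$ [FS] and for the non-convex perturbations of [CD]. It is also unique for almost all parameters of the Biskup–Kotecký model [Bu]. The assumption serves only to exclude different phases in different parts of $D$, and Theorem 1.1 does not need it. We do not treat non-zero tilt.

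### 1.2. Strategy

Following [BK, BS] and especially [BCS], we write $e^{-V}$ as a mixture of even, uniformly log-concave weights, and we condition on the mixing variables. The proofs of the height gap in [SS1, M2] construct the law of the contour near a typical point. That would be awkward in a merely ergodic environment, so we take another route.

The conditioned model has reflection clusters at every level, as in [Sh, CAP]. They play the part of Lupu's metric graph clusters [Lu], and they converge to the first passage sets of [ALS]. We let $t_c$ be the level above which $\{\phi>t\}$ does not percolate from a zero boundary, and we prove that $t_c\le\lambda$. This traps each contour between two first passage sets, which meet only along a level line of the GFF.

At level $t_c$, a reflection identity shows that a strip of length $L$ is crossed with probability $O(e^{-L})$. If $t_c>\lambda$, then duality and sign symmetry supply many places where the crossing can be cut at bounded cost. The bound improves to $o(e^{-L})$, and this forces $t_c$ to be smaller still. The argument is in the spirit of the enhancements of Aizenman and Grimmett [AG], and of the improvement of an optimal constant in [GM].

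### 1.3. Outline

Section 2 recalls what we need about the GFF. Section 3 introduces the conditioned model and its reflections, and Section 4 proves its GFF limit in rough domains. Section 5 contains crossing estimates, and Section 6 proves $t_c\le\lambda$. The two theorems are deduced in Section 7.

## 2. Gaussian Free Fields

Let $h$ be a GFF in the unit disc $\mathbb D$ with piecewise constant boundary data.

**First passage sets** [ALS, Section 4]. Suppose the data are at least $s$. Consider a random closed connected set $A\supset\partial\mathbb D$ and a decomposition $h=s+\nu+h^A$ such that

- $\nu$ is a non-negative measure supported on $A$, and
- given $(A,\nu)$, the field $h^A$ is a zero-boundary GFF in $\mathbb D\setminus A$.

Such a set exists, is unique, and is determined by $h$. We denote it by $A^+_s$. It almost surely misses any given interior point, and $A^+_{s-\varepsilon}$ decreases to $A_s^+$ as $\varepsilon\downarrow0$. For data at most $s$, the set $A^-_s$ is defined by changing signs.

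**Level lines** [SS2; PW, Section 5]. Suppose the data alternate between $s$ and $s+2\lambda$ on two or on four arcs. Then $h$ determines one simple curve, or two disjoint simple curves, which pair the jump points and otherwise avoid $\partial\mathbb D$. For two arcs the curve is an $SLE(4)$.

Given the curves, $h$ is a GFF with constant data $s$ or $s+2\lambda$ in each complementary region. By the uniqueness above, $A^+_s$ does not enter the regions with data $s$, and $A^-_{s+2\lambda}$ does not enter those with data $s+2\lambda$.

## 3. The Ginzburg-Landau Model

### 3.1. Mixtures

**Lemma 3.1.** *There are $K>0$ and even $C^2$ functions $V_0,Y$ such that $V_\theta=V_0+\theta Y$ satisfies $0<c\le V_\theta''\le C<\infty$ for $\theta\in[0,1]$, and*
$$e^{-V}=\int_0^1e^{-V_\theta}\,\theta^{1/K-1}\,d\theta .$$

*Proof.* Choose $S$ and a small $\varepsilon>0$ so that $V''\ge\varepsilon$ on $[S,\infty)$, and so that $W=V-\varepsilon s^2/2$ has $W''(0)>0$ and $W'>0$ on $(0,S]$. For large $K$ we have $W''+K(W')^2>0$ on $[0,S]$, so $Y_0=e^{KW}$ is convex there.

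Extend $Y_0$ to an even $C^2$ function by letting $Y_0''$ decrease linearly to zero on $[S,S+\delta]$ and vanish afterwards. For small $\delta$, the function $V-K^{-1}\log Y_0$ has bounded second derivative, which is at least $\varepsilon/2$.

Put
$$\Psi(y)=\int_0^1e^{-\theta y}\theta^{1/K-1}d\theta=\Gamma(1/K)\,y^{-1/K}(1+r(y)).$$
Here $r,r',r''$ decay exponentially. So for $Y$ a large multiple of $Y_0$, the function $V_0=V+\log\Psi(Y)$ is uniformly convex with bounded second derivative. Finally $e^{-V}=e^{-V_0}\Psi(Y)$. ∎

Given $\phi$, we sample independent variables $\theta_e$ from this mixture. Given $\theta$, the field is a gradient model with potentials $V_e=V_{\theta_e}$. Until Section 7 we condition on $\theta$.

### 3.2. The Conditioned Model

A *model* lives on a finite set $\Lambda\subset\mathbb Z^2$ with connected complement. Edges inside $\Lambda$ carry the potentials $V_{\theta_e}$. A boundary edge $e$ with inner endpoint $y$ contributes $V_e(\phi_y-b_e)$, where $V_e$ is any finite even convex function with $V_e''\ge c$. We call $b$ the *data* and regard $b_e$ as the height at the outer end of $e$. The law and the partition function are denoted by $\mathbf P_b$ and $Z(b)$.

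By convexity, $\mathbf P_b$ satisfies the FKG inequality and increases stochastically with $b$.

For a vector field $\psi=(\psi_x(\phi))_{x\in\Lambda}$, extended by zero, set
$$\mathcal E(\psi)=\mathbf E\Big[\sum_eV_e''(\nabla\phi(e))\,\nabla\psi(e)^2+\sum_{x,y}(\partial_y\psi_x)^2\Big].$$
The Helffer–Sjöstrand representation [HS, NS] states that
$$\operatorname{Var}F=\max_\psi\{2\mathbf E\langle DF,\psi\rangle-\mathcal E(\psi)\},\qquad \operatorname{Cov}(F,F')=\mathbf E\langle DF',\psi^F\rangle,\tag{3.1}$$
where $\psi^F$ is the maximizer. Boundary potentials with kinks are handled by approximation. In particular we have the Brascamp–Lieb bound: $\operatorname{Var}\phi(f)$ is at most a constant times the squared discrete $H^{-1}(\Lambda)$ norm of $f$.

For $G\colon\Lambda\to\mathbb R$, let $b+G$ be the data $b_e+G(y)$, and let $\|\nabla G\|^2$ be the Dirichlet sum over interior edges. For every event $\mathcal A$,
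$$\mathbf P_{b+G}(\mathcal A+G)\ge e^{-C\|\nabla G\|^2}\,\mathbf P_b(\mathcal A)^2 .\tag{3.2}$$
This is Pfister's argument [Pf]. We have $H_{b+G}(\phi+G)+H_{b-G}(\phi-G)\le 2H_b(\phi)+C\|\nabla G\|^2$. Apply Cauchy–Schwarz on $\mathcal A$, and use Prékopa's inequality $Z(b+G)Z(b-G)\le Z(b)^2$. If the boundary potentials also satisfy $V_e''\le C$, then $G$ may take separate values at the outer endpoints, with the boundary edges included in $\|\nabla G\|^2$.

### 3.3. Reflections

Take independent standard exponential variables $\omega_e$, and define $r_e\ge|\nabla\phi(e)|$ by $V_e(r_e)=V_e(\nabla\phi(e))+\omega_e$. To $e=xy$ attach the closed interval $I_e$ of length $r_e$ centred at $(\phi_x+\phi_y)/2$.

By convexity, $r_e$ is a 1-Lipschitz function of $\nabla\phi(e)$. Hence both endpoints of $I_e$ increase with $\phi_x$ and with $\phi_y$. When we shift or couple fields, we keep $\omega$ fixed.

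The joint weight of $(\phi,r)$ has the form $\prod_e\mathbf 1\{|\nabla\phi(e)|\le r_e\}\,\mu_e(dr_e)\,d\phi$. Moreover
$$s\in I_e\iff|\phi_x-s|+|\phi_y-s|\le r_e .\tag{3.3}$$
So if every edge leaving a set of vertices has $s\in I_e$, then reflecting the heights of that set about $s$, with $r$ fixed, preserves the weight.

We use three kinds of paths *above $s$*:

- a *strong path* consists of edges with $I_e\subset(s,\infty)$;
- a *site path* is a curve, in the part of the triangulation spanned by $\Lambda$, on which $\phi>s$;
- a *weak path* is a curve which meets no edge with $I_e\subset(-\infty,s)$.

Paths *below $s$* are defined symmetrically. Apart from boundary edges, strong paths are site paths, and site paths are weak paths. A topological rectangle is crossed one way by a strong path below $s$, or else the other way by a weak path above $s$.

An event is *increasing* if it increases with $\phi$ and with the upper endpoints of the intervals. Such events are positively correlated.

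An *exploration* successively reveals heights on a set connected to the boundary, and whether $s\in I_e$ for some adjacent edges. Suppose $\phi_x$ is known and $s\in I_{xy}$. By (3.3), the edge then acts on $y$ as a boundary edge with data $s$ and potential $V_e(|\phi_x-s|+|\cdot|)$. Thus what remains after an exploration is again a model.

In particular, suppose the data are at least $s$, and reveal the strong cluster above $s$ attached to the boundary. The remaining components, called *holes*, are independent models with constant data $s$.

## 4. Dynamics and Homogenization

### 4.1. Coupling

The next lemma uses the Langevin coupling of [FS] followed by a shift, as in [M1].

**Lemma 4.1.** *Let $\phi,\phi'$ satisfy the Gibbs equations for the same $\theta$ in a ball $B$ of radius $n$, and let $d=\operatorname{dist}(\cdot,\partial B)/n$. There is a coupling in which $\bar\phi=\phi-\phi'$ satisfies*
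$$\mathbf E\sum_Bd^2|\nabla\bar\phi|^2\le Cn^{-2}\,\mathbf E\sum_B\bar\phi^2.\tag{4.1}$$
*Suppose also that the averages of both fields over each square of side $\ell$ in $B$ have second moment at most $K\log(4n/\ell)$. Then the two laws on $\frac12B$ are mutually contiguous as $n\to\infty$.*

*Proof.* Freeze both fields outside $B$, run the two Langevin dynamics with the same noise, and take a stationary law of the pair. Then $\partial_t\bar\phi=\operatorname{div}(c_t\nabla\bar\phi)$ with $c\le c_t\le C$. The expectation of $\sum d^2\bar\phi^2$ is constant in time, so summation by parts gives (4.1).

For the second claim, partition $B$ into squares of side about $\max(1,\varepsilon nd)$ and use the Poincaré inequality on each. This gives
$$n^{-2}\mathbf E\sum\bar\phi^2\le C\varepsilon^2\,\mathbf E\sum d^2|\nabla\bar\phi|^2+C(K,\varepsilon).$$
So both sides of (4.1) are bounded.

Let $G$ be $\bar\phi$ times a cutoff which vanishes on $\frac12B$ and equals one near the boundary of $\frac34B$. Its Dirichlet sum in $\frac34B$ is tight. Apply (3.2) to the two Gibbs kernels in $\frac34B$. ∎

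**Lemma 4.2.** *Let $\mathcal P$ be an ergodic law for $\theta$. There is exactly one stationary law $\mathbf Q$ of $(\theta,\nabla\phi)$ with marginal $\mathcal P$ under which $\phi$ is Gibbs given $\theta$ and $\mathbf E(\phi_x-\phi_0)^2=o(|x|^2)$. It is ergodic. It is the local limit of the zero-data models in large balls, seen from a uniform point.*

*Proof.* Subsequential limits of the zero-data models have these properties, by Brascamp–Lieb. Couple two such laws with the same $\theta$. The right side of (4.1) is $o(n^2)$, so the laws agree. Conditioning $\mathbf Q$ on an invariant event gives another such law, so $\mathbf Q$ is ergodic. ∎

### 4.2. The Gaussian Limit

Fix $\mathcal P$. Under $\mathbf Q$, condition on $\theta$ and on the field outside a box of side $L$. Minimize $\mathcal E$ in the box over vector fields equal to $\xi\cdot x$ on its boundary, and call the expected minimum $L^2a_L(\xi)$.

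The quadratic forms $a_L$ are uniformly elliptic. Let $a$ be a subsequential limit. After a linear change of coordinates of determinant one and a rescaling of the heights, **we assume that $a(\xi)=|\xi|^2$.** This defines $A$ and $\sigma$.

Remove from the plane all edges with both endpoints outside $\Lambda$. Each bounded component $\Omega$ of what remains is simply connected, and carries a model of its own. A sequence of such models with base points is *admissible* if

- $\Omega_n$ has diameter $O(n)$ and contains a ball of radius of order $n$ about the base point, and
- for each $\varepsilon>0$, the empirical distribution of $\theta$ over the squares of side $\varepsilon n$ in $\Omega_n$ converges uniformly to $\mathcal P$.

Macroscopic subdomains inherit these properties. The *chart* $\Phi\colon\Omega_n\to\mathbb D$ is a conformal map sending the base point to $0$. We view fields, paths and test functions in the chart, and *depth* means distance to the boundary there.

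By Beurling's estimate, the mesh of the lattice in the chart tends to zero uniformly. By Koebe's theorem, $\|\nabla(g\circ\Phi)\|^2\le C\operatorname{Lip}(g)^2$.

**Proposition 4.3.** *Consider an admissible sequence with bounded data.*

*(i) The field $\phi-\mathbf E\phi$ converges to a zero-boundary GFF. For $g\in C_c^\infty(\mathbb D)$, its pairing with $\Delta g$ is asymptotically independent of all the heights outside any neighbourhood of $\operatorname{supp}g$.*

*(ii) Let the data be $G=g\circ\Phi'$, where $g$ is Lipschitz and $\Phi'$ is the chart of an admissible domain containing $\Omega_n$. Then $\mathbf E\phi$ minus the harmonic extension of $G$ from $\partial\Omega_n$ tends to zero as a distribution.*

*(iii) If $\Phi'=\Phi$ and $u$ is the harmonic extension of $g$, then $\log\big(Z(G)/Z(0)\big)\to-\frac12\int|\nabla u|^2$.*

By monotonicity, (ii) extends to piecewise constant data.

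*Proof.* The mean of $\phi$ is bounded, and $\operatorname{Var}(\phi_x-\phi_y)\le C\log(2+|x-y|)$. By Lemma 4.2, the configuration seen from a uniform point of any macroscopic square therefore converges to $\mathbf Q$.

*Step 1: upper bound on the energy.* For $G=g\circ\Phi$, let $J_G=\sum V_e'(\nabla\phi(e))\nabla G(e)$, summed over interior edges. Tile a compact part of the domain by boxes of side $L$, separated by lattice lines. Let $\mathcal F$ be generated by the heights outside the boxes, and set
$$W(G)=\mathbf E\sum V_e''\,(\nabla G)^2-\mathbf E\operatorname{Var}(J_G\mid\mathcal F).$$

By (3.1), each box contributes to $W(G)$ the expected minimal energy of a vector field equal to $G$ on its boundary. On most boxes $G$ is nearly affine. The other edges contribute little if $L$ is large and the tiled part is nearly everything. Averaging over the position of the tiling and using the local limit, we find for each $\varepsilon>0$ a tiling with
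$$\limsup_n W(G)\le\int|\nabla g|^2+\varepsilon.\tag{4.2}$$
Boxes are needed only near $\operatorname{supp}g$.

*Step 2: lower bound on the energy.* Suppose $\mathcal E(\psi_n)$ is bounded and $\nabla\mathbf E\psi_n$ converges weakly to $\nabla v$. We claim that
$$\liminf_n\mathcal E(\psi_n)\ge\int|\nabla v|^2.\tag{4.3}$$

Work in the coordinates $x/n$ and fix a small square $U$. View $(\theta,\nabla\phi,n\nabla\psi_n,n\partial\psi_n)$ from a uniform point of $nU$. Pass to a limit, and take conditional expectations given $(\theta,\nabla\phi)$. This gives stationary square-integrable fields $p(e)$ and $q(x,y)$ under $\mathbf Q$.

The field $p$ is curl-free, and its mean $\xi$ is the average of $\nabla v$ on $U$. Integration by parts against local test functions gives $\partial_yp(x,x')=q(x',y)-q(x,y)$ weakly. By Jensen and Fatou, the limiting energy in $nU$ is at least $|U|\mathfrak e$, where
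$$\mathfrak e=\mathbf E_{\mathbf Q}\Big[\sum_{i=1,2}V''_{(0,e_i)}\,p(0,e_i)^2+\sum_yq(0,y)^2\Big].$$
It suffices to show that $\mathfrak e\ge|\xi|^2$.

On a box of side $L$, let $\chi$ have gradient $p-\xi$ and average zero. By the ergodic theorem, the average of $\mathbf E\chi^2$ over the box is $o(L^2)$. Also $\partial_y\chi_x=q(x,y)-\bar q(y)$, where $\bar q$ is the average over $x$ in the box. We have $\mathbf E\sum_y\bar q(y)^2\to0$, because distant translates of $q(0,\cdot)$ are almost orthogonal.

Multiply $\chi$ by a cutoff which equals one except within distance $\kappa L$ of the boundary, and add $\xi\cdot x$. This is a competitor for $a_L(\xi)$, so $\limsup_La_L(\xi)\le\mathfrak e+O(\kappa)$. This proves (4.3).

*Step 3: proof of (i).* Let $f=-\Delta g$ with $g\in C_c^\infty$, and let $X=\phi(f)-\mathbf E\phi(f)$. By (3.1) and (4.3), $\limsup\operatorname{Var}X\le\int|\nabla g|^2$. We may move the mass of $f$ in each box to its boundary, at a cost $O(L/n)$ in $L^2$. So we treat $X$ as $\mathcal F$-measurable.

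Put $\bar J=\mathbf E[J_G\mid\mathcal F]$. Integration by parts gives $\mathbf E[\bar JF]=\mathbf E[\partial_GF]$ for $\mathcal F$-measurable $F$, and $\mathbf E\bar J^2=W(G)$. In particular $\mathbf E[\bar JX]\to\int|\nabla g|^2$. Together with (4.2), this gives
$$\limsup_n\mathbf E(X-\bar J)^2\le\varepsilon.\tag{4.4}$$

Hence, for smooth bounded $F$ and any bounded function $Y$ of the heights away from $\operatorname{supp}g$,
$$\mathbf E[YXF(X)]=\mathbf E[YF'(X)]\int|\nabla g|^2+o(1).$$
This is Stein's identity, and it gives both normality and independence. General test functions follow by density in $H^{-1}$ and the Brascamp–Lieb bound.

*Step 4: proof of (ii) and (iii).* Interpolate through the data $tG$, $0\le t\le1$. At $t=0$, both $\mathbf E\phi$ and $\partial_t\log Z$ vanish by symmetry.

By (3.1), $-\partial_t^2\log Z$ is the minimal energy of a vector field with boundary values $G$. It is at most $W(\tilde g\circ\Phi)$ for any Lipschitz $\tilde g$ equal to $g$ near the circle. By (4.2) and (4.3) it converges to $\int|\nabla u|^2$, which proves (iii).

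Next, $\partial_t\mathbf E\phi=G-\mathbf E\psi^{J_G}$ and $\mathcal E(\psi^{J_G})\le C\|\nabla G\|^2$. So the interpolation of $\mathbf E\phi-G$ is bounded in $H_0^1$. It remains to show that $\mathbf E\phi(f)\to0$ for $f=-\Delta g'$ with $g'\in C_c^\infty$.

Without changing the data, we may cut $G$ off so that it vanishes near $\operatorname{supp}g'$. Then $\partial_t\mathbf E\phi(f)=-\operatorname{Cov}(J_G,\phi(f))$. By (4.4), we may replace $\phi(f)$ by the variable $\bar J$ associated with $g'$. That variable has conditional mean zero given the heights on which $J_G$ depends, so the covariance tends to zero. ∎

**Remark 4.4.** Steps 1–3 apply unchanged to zero-data models in balls of radius much larger than $n$, tested at scale $n$ against functions of integral zero. The limit is then the whole-plane GFF.

## 5. Crossing Estimates

In Sections 5 and 6, probabilities are understood in the limit superior as $n\to\infty$. Bounds are uniform over admissible sequences whose data obey the stated bounds. By passing to almost surely convergent subsequences, such bounds also apply to the random models left by explorations. All statements hold with signs reversed as well.

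### 5.1. Strong Clusters and Weak Paths

**Lemma 5.1.** *Suppose the data are piecewise constant and at least $s$. Then the union of $\partial\mathbb D$ and the strong cluster above $s$ attached to it converges to $A_s^+$ in the Hausdorff sense, jointly with the field.*

*Proof.* Write $\phi-s$ as its non-negative restriction to the cluster plus its restriction to the holes. Pass to a joint subsequential limit, with limit set $A$.

The components of $\mathbb D\setminus A$ are Carathéodory limits of holes. By Proposition 4.3(i) they carry conditionally independent zero-boundary GFFs. The part of a test function within distance $\varepsilon$ of the cluster has $H^{-1}$ norm $O(\varepsilon)$ in the holes, because the cluster is connected to the boundary. That part is negligible by Brascamp–Lieb. So $A$ satisfies the characterization in Section 2. ∎

**Lemma 5.2.** *Suppose the data are bounded.*

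*(a) For compact $K\subset\mathbb D$ and $\varepsilon>0$, the probability that $K$ contains a weak path above $M$ of diameter at least $\varepsilon$ tends to zero as $M\to\infty$.*

*(b) Suppose the data are at most $s-\varepsilon$ on an arc $J$. The probability that a weak path above $s$ crosses lengthwise the box of depth $\rho$ along $J$ tends to zero as $\rho\to0$.*

*Proof.* We begin with a way of removing very low data.

*Cleaning.* Suppose an exploration has left an admissible domain $\Omega'$ with data at most $M$, whose base point lies in a fixed compact set. Fix a small $\kappa>0$ and let $M'=C(\kappa)M$. Explore, one at a time, the strong clusters below $-M'$ attached to boundary edges with data below $-M'$. Stop if one of them, $\mathcal C$, reaches diameter $\kappa$ in the chart of $\Omega'$.

If we stop, the boundary of $\Omega'\setminus\mathcal C$ has an arc along $\mathcal C$ with harmonic measure at least $c\kappa$ and data at most $-M'$. Let $u$ be harmonic in $\Omega'\setminus\mathcal C$ with smooth boundary values in $[-M',M]$, equal to $-M'$ on the middle half of this arc and to $M$ off the arc.

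The final data are at most $u+1$. If $C(\kappa)$ is large, then $u+1\le-M$ near the base point. By monotonicity and Proposition 4.3, one of finitely many fixed averages $\phi(f_i)$ is then below $-M/2$ with conditional probability at least $1/2$. These averages are tight in the original model, so stopping is unlikely for large $M$.

If we do not stop, all data are now at least $-M'$. The boundary has changed only within distance $\kappa$ of the places where they were lower.

*Walls.* Let $R$ be a box whose bottom side lies on the circle, where the data are less than $s$. Reveal the strong cluster below $s$ attached to the bottom, using only edges in $R$. If a weak path above $s$ crosses $R$ from left to right, the cluster stays beneath it.

Let $\Omega'$ be the unexplored domain above the cluster. Its boundary contains an arc $J'$ running from the left side of $R$ to the right side, on which the data equal $s$. All data are at most $M$, for any large $M\ge s$.

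Clean with $\kappa$ much smaller than the harmonic measure of $J'$. If the cleaning does not stop, compare with Lipschitz data equal to $s$ on most of $J'$ and to $-M'$ off $J'$. At depth $w$ above the middle third of $J'$, in the chart of $\Omega'$, the field then dominates one whose mean is at least
$$s-Cw(|s|+M').\tag{5.1}$$

*Proof of (a).* We may take $K$ to be a centred disc. The path crosses one of finitely many vertical or horizontal slabs. Take this slab as $R$, take $s=M$, and put the base point in the slab above $K$. The harmonic measure of $J'$ is then bounded below.

By (5.1), the mean exceeds $M/2$ at a depth $w$ which does not depend on $M$. By Koebe's theorem, that region contains the support of one of finitely many fixed test functions. Tightness concludes as before.

*Proof of (b).* Take the thin box as $R$, and fix $M$ so large that the cleaning is unlikely to stop. At depth $\sqrt\rho$ and beyond, the two charts agree up to $o_\rho(1)$. So $J'$ covers all of $J$ except short end pieces.

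Let $f$ average over depths between $\sqrt\rho$ and $2\sqrt\rho$ above the middle of $J$. In the original model, $\phi(f)$ has mean at most $s-\varepsilon+o_\rho(1)$ and variance $o_\rho(1)$. After the exploration, it dominates a variable with mean $s-o_\rho(1)$ and variance $o_\rho(1)$. Hence the crossing is unlikely. ∎

### 5.2. Hooking

By duality, Lemma 5.2 has two consequences, each with probability close to one.

- *Teeth.* Under the hypothesis of (b), a strong path below $s$ joins $J$ to depth $\rho$ inside the thin box.
- *Networks.* Fix a corridor in the interior and raise the field on it by a large constant. The corridor then contains a connected grid of strong paths above any prescribed level, with mesh as fine as we like. This grid meets every path that travels a macroscopic distance in the corridor. If we only know that there are no long low site paths, we get a grid of site paths.

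A *cross* is a pair of paths. The first crosses a rectangle $R$ in one direction, and the second crosses a rectangle $R'$ in the other direction. The rectangles overlap like a plus sign, each protruding from the other at both ends.

Suppose the first path is above $u$ and the second is below $u'$. To *hook* the cross is to add a smooth compactly supported function which

- equals a chosen constant $c$ near $R\cap R'$, is at least $c$ near $R$, and is at most $c$ near $R'$;
- is very large on two corridors starting at the ends of $R$, and very negative on two corridors starting at the ends of $R'$.

The two paths survive, above $u+c$ and below $u'+c$. The networks prolong them along the corridors, and join them to the boundary if the corridors meet teeth. The added function has bounded Dirichlet sum, so (3.2) applies to it.

Teeth, networks and (3.2) give the following at once. We now use the strip $\mathbb R\times(0,\pi)$ as the chart.

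**Lemma 5.3.** *Suppose the data are bounded, and are at least $s+\varepsilon$ on the top and bottom of a unit block of the strip. With probability bounded below, a strong path above $s$ joins top to bottom inside the block.*

### 5.3. The Reflection Bound

The top and bottom boundary over $(0,L)$ are called the *sides* of the *window*. The two remaining boundary arcs are the *ends*. Let $\mathcal N_s$ be the increasing event that no strong path below $s$ joins the two sides.

**Lemma 5.4.** *Suppose the data are $0$ on the sides and lie in $[s,B]$ on the ends, where $s>0$. There is a model $\mathbf P'$ on the same domain, with data bounded by $2B$ and equal to $0$ on the bottom of $(1,L-1)$, such that for every increasing event $\mathcal A$,*
$$\mathbf P(\mathcal N_s\cap\mathcal A)\le C(B)\,e^{-(s/2\lambda)^2L}\,\mathbf P'(\mathcal A).\tag{5.2}$$
*The same holds with top and bottom exchanged. Consequently, if the data are at most $0$ on the sides and at most $s+1$ on the ends, then*
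$$\mathbf P(\text{a site path above } s\text{ crosses the window})\le C(s)\,e^{-(s/2\lambda)^2L}.\tag{5.3}$$

*Proof.* Raise the data to a Lipschitz function $g$ of the real part, with $g=0$ on $[1,L-1]$ and $g=B$ off $[\frac12,L-\frac12]$. Call a boundary edge a source if $g<s$ there.

Suppose no strong path below $s$ joins a top source to a bottom source. Reflect about $s$ the data of the top sources and the heights of their strong cluster. This map preserves weights, is injective, and raises all heights and intervals. Its image lies in the model $\mathbf P'$ with data $s+|g-s|$ on top and $g$ on the bottom.

So the left side of (5.2) is at most $\mathbf P'(\mathcal A)Z'/Z$. The Dirichlet integrals of the two harmonic extensions differ by $4s^2L/\pi+O(1)$. Since $2/\pi=1/(2\lambda)^2$, Proposition 4.3(iii) gives (5.2).

For (5.3), shrink the window by one unit at each end, and raise the data to $0$ inside it and to $s+1$ outside it. By FKG and Lemma 5.3, at the cost of a constant factor we may also require strong crosscuts above $s$ in the two unit blocks. Then $\mathcal N_s$ holds. ∎

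## 6. The Height Gap

Call $t$ *subcritical* if, for every admissible sequence with zero data and every compact $K\subset\mathbb D$,
$$\lim_{\rho\to0}\mathbf P(\text{a site path above }t\text{ joins }K\text{ to depth }\rho)=0.$$
Let $t_c$ be the infimum of the subcritical levels.

**Theorem 6.1.** $t_c\le\lambda$.

Applying the definition in the holes of a strong cluster and using Lemma 5.1, we obtain:

**(Confinement)** *Suppose the data are piecewise constant and at least $s$, and $t-s>t_c$. With probability tending to one, every site path above $t$ which starts next to the boundary, or meets the strong cluster above $s$ attached to it, stays within distance $o(1)$ of $A^+_s$.*

Fix $M>2\lambda+2$ with $((M-1)/2\lambda)^2\ge20$. Let $q_t(L)$ be the supremum of the probability that a site path above $t$ crosses the window $(0,L)$. The supremum is over admissible sequences with data at most $0$ on the sides and at most $M$ on the ends. The function $q_t$ is non-increasing, and we set $q_t(L)=1$ for $L\le0$.

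Cover the circle by $O(1/\rho)$ half-discs of radius $2\rho$. A path from one of them to $K$ crosses a window of length $\log(1/\rho)-O(1)$. Hence
$$q_t(L)=o(e^{-L})\quad\Longrightarrow\quad t\text{ is subcritical}.\tag{6.1}$$
The same covering and (5.3) show that $t_c\le2\lambda$.

### 6.1. Four Arcs

The *four-arc model* has data $0$ on the sides and $2\lambda$ on the ends. Let $\mathcal L$ be the event that the two level lines of the limiting GFF cut off the two sides. On $\mathcal L$, the middle region joins the ends and has data $2\lambda$. Otherwise it joins the sides and has data $0$.

**Lemma 6.2.** *In any joint subsequential limit of the four-arc model:*

*(a) If $s<2\lambda$ and a strong path below $s$ joins the sides, then $\mathcal L$ fails almost surely. If $s>0$ and a strong path above $s$ joins the ends, then $\mathcal L$ holds almost surely.*

*(b) Let $t\ge\max(t_c-\delta,\lambda)$. Suppose a site path above $t$ is joined to both ends by strong paths above $\lambda$. Then $\mathcal L$ holds, outside an event whose probability tends to zero with $\delta$.*

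*Proof.* The first path in (a) stays close to $A^-_{2\lambda}$ by Lemma 5.1. On $\mathcal L$ it can therefore pass the middle region only by running along one of the ends. Lemma 5.2(b) excludes this. The second claim follows from the symmetry $\phi\mapsto2\lambda-\phi$.

In (b), confinement keeps the three paths close to $A^+_{-2\delta}$, which decreases to $A_0^+$. If $\mathcal L$ fails, they can pass the middle region only by running along a side. Lemma 5.2(b) excludes this as well. ∎

**Corollary 6.3.** *Fix two rectangles as in Section 5.2 and levels with $u'-u<2\lambda$. In the four-arc model, the probability of a cross formed by a strong path above $u$ and a strong path below $u'$ tends to zero.*

*Proof.* Otherwise hook the cross so that both levels lie in $(0,2\lambda)$, after weakening them if necessary. Join the first path to the ends and the second to the sides. By (3.2), the two events of Lemma 6.2(a) would then occur together with positive probability. ∎

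### 6.2. The Gain

**Proposition 6.4.** *If $t_c>\lambda$, then $\lim_{\delta\downarrow0}q_{t_c-\delta}(L)=o(e^{-L})$.*

*Proof.* Fix $\alpha$ with $2\lambda-t_c<\alpha<\lambda$. For large $L$ put $s=2\lambda-1/L$. Take $t=t_c-\delta$, with $\delta$ so small that $t>\lambda$ and $s-t\le\alpha$.

*Step 1: reduction.* Shrink the window by a constant and raise the data. We may then assume that the data are the four-arc data plus a Lipschitz function $g_0\ge0$, which vanishes on $[-3,L+3]$ and equals $M-2\lambda$ off $[-4,L+4]$. The event to be estimated becomes
$$\mathcal S=\{\text{a site path above }t\text{ crosses }[-2,L+2]\}.$$

Let $\mathcal H$ be the event that the blocks $[-2,-1]$ and $[L+1,L+2]$ contain strong crosscuts above $\lambda$. Its conditional probability given $\phi$ is increasing. So $\mathbf P(\mathcal S)\le C\mathbf P(\mathcal S\cap\mathcal H)$ by FKG and Lemma 5.3.

Subtracting $g_0$ preserves the event $(\mathcal S\cap\mathcal H)\setminus\mathcal N_s$. By (3.2) and Lemma 6.2, its probability tends to zero as $\delta\to0$ with $L$ fixed. Corollary 6.3 also carries over to the present model by (3.2). It remains to prove, uniformly in $\delta$, that
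$$\mathbf P(\mathcal S\cap\mathcal N_s)=o(e^{-L}).\tag{6.2}$$
Note that $\mathbf P(\mathcal N_s)\le Ce^{-L}$ by (5.2).

*Step 2: regular blocks.* Choose $m\sim L/10$ disjoint blocks of length $10$ in $(2,L-2)$. In each block use the horizontal coordinate $x\in[0,10]$.

Given a radius $r$ and an integer $k_0$, place rectangles $R_0,\dots,R_{k_0}$ at the centre of the block. The rectangle $R_k$ has half-width $(1+k/k_0)r/4$ and half-height $(2-k/k_0)r/4$. For $k>l$, a horizontal crossing of $R_k$ and a vertical crossing of $R_l$ form a cross. Let $T_k$ be the horizontal crossing height of $R_k$, which is non-increasing in $k$.

Call a block *regular* if:

1. no weak path above $\lambda$ crosses lengthwise a box of depth $\rho$ along an arc $[i/2,(i+1)/2]$ of its top or bottom;
2. the central ball of radius $r$ lies in a hole of the strong cluster below $M_0$ attached to the boundary, and this hole is contained in the block;
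3. $|T_k-M_0|\le M_1$ for all $k$;
4. at depth at least $\rho/4$ in the block, no site path above $M_2$ or below $-M_2$ has diameter $\kappa$ or more.

Given $\varepsilon>0$, we choose the parameters in the order $\rho$, $M_0>M$, $r$, $M_1$, $k_0$, $\kappa\ll\min(\rho,r/k_0)$, $M_2$. None depends on $L$, and $k_0$ is specified in Step 3. We claim that they can be chosen so that, for each block,
$$\mathbf P(\mathcal N_s,\ \text{the block is not regular})\le\varepsilon e^{-L}.\tag{6.3}$$

For the increasing bad events, use (5.2) and apply Lemma 5.2 to $\mathbf P'$. This covers condition 1 and the upper bounds in conditions 3 and 4. It also excludes weak paths above $M_0$ across $1\le x\le2$ or $8\le x\le9$. By duality those sub-blocks then contain strong crosscuts below $M_0$, which confine the hole.

The remaining bad events are decreasing. By FKG, each meets $\mathcal N_s$ with probability at most $Ce^{-L}$ times its own probability. Low site paths are unlikely by Lemma 5.2(a). The cluster below $M_0$ is unlikely to hit a small central ball, as we see by lowering the data to zero and using Lemma 5.1. This proves (6.3).

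*Step 3: a dichotomy.* Let $\zeta=(\lambda-\alpha)/2$. We use only levels $u\in M_0+\zeta\mathbb Z$ with $|u-M_0|\le M_1+2\lambda$.

A *positive cross* consists of a weak path above $u$ and a site path below $u-\alpha$, in two of the rectangles $R_k$ and in either orientation. A *negative cross* consists of a weak path below $u$ and a site path above $u+\alpha$. We claim that, with probability tending to one, every regular block contains one or the other.

If $k_0$ is large, condition 3 gives an index $k$ with $T_{k-2}-T_{k+2}\le\zeta$. Choose levels
$$u\in(T_{k-2}+\alpha,\ T_{k-2}+\alpha+\zeta],\qquad u'\in[T_{k+2}-\alpha-\zeta,\ T_{k+2}-\alpha).$$

A site path below $u-\alpha$ crosses $R_{k-2}$ vertically. If there is no positive cross, then no weak path above $u$ crosses $R_{k-1}$ horizontally. So a strong path below $u$ crosses $R_{k-1}$ vertically.

In the same way, if there is no negative cross, a strong path above $u'$ crosses $R_{k+1}$ horizontally. These two strong paths form a cross with $u-u'\le2\alpha+3\zeta<2\lambda$, which Corollary 6.3 excludes.

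*Step 4: symmetry.* Reflecting any collection of holes from condition 2 about $M_0$ preserves the law. It preserves $\mathcal N_s$, which depends only on the cluster below $M_0$. In each reflected hole it exchanges positive and negative crosses.

So, conditionally on the configuration up to these reflections, each block which satisfies condition 2 and contains a cross has a positive cross with probability at least $1/2$, independently of the others.

By (6.3), Markov's inequality and a binomial estimate, the following holds on $\mathcal N_s$ outside an event of probability $(10\varepsilon+o_L(1))e^{-L}$. At most $m/10$ blocks are irregular, and at least $m/3$ blocks contain a positive cross.

*Step 5: surgery.* Suppose $\mathcal S\cap\mathcal N_s$ holds, and block $j$ is regular and has a positive cross. Hook the cross with $c=s-u$. Its weak path is then above $s$ and its site path is below $t$.

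Lead the two positive corridors to the regions $1\le x\le3$ and $7\le x\le9$, and raise the field on these regions at all depths at least $\rho/4$. Keep all negative parts of the shift in $4\le x\le6$, and lead the negative corridors to the teeth given by condition 1 on the top and bottom. The shift is non-positive along these teeth. By condition 4, a fixed amplitude produces the required grids of site paths. So the shift $g$ can be taken from a finite family $\mathcal G$, whose size and Dirichlet norms do not depend on $L$.

After the shift, a path below $t$ joins the top and bottom of block $j$. So no site path above $t$ crosses this block. Every other block is still crossed.

The event $\mathcal N_s$ also still holds. Before the shift, a weak path above $s$ joined the two ends. Its part before first reaching $x=3$ and its part after last leaving $x=7$ survive. By condition 1, both parts reach depth $\rho$ inside the raised regions. The grids join them to the weak path of the cross.

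Let $\mathcal B_j$ be the event that $\mathcal N_s$ holds and $j$ is the only block not crossed by a site path above $t$. These events are disjoint, and the shifted configuration lies in $\mathcal B_j$.

*Step 6: the cost of surgery.* Put $D_g=e^{H(\phi)-H(\phi+g)}$, so that $\mathbf P(\mathcal A+g)=\mathbf E[D_g\mathbf 1_{\mathcal A}]$. Since $V_e''\le C$, we have $D_gD_{-g}\ge c_1>0$ for all $g\in\mathcal G$.

A product of variables $D_{-g}$ from distinct blocks has mean one. So the probability that at least $m/10$ blocks have some $D_{-g}>K$ is at most $(2|\mathcal G|)^mK^{-m/10}$. This is less than $e^{-2L}$ for large $K$.

Call a block *good* if it is regular, has a positive cross, and has $D_g\ge c_1/K$ for all $g\in\mathcal G$. By Step 5,
$$\sum_j\mathbf P(\mathcal S\cap\mathcal N_s,\ j\text{ is good})\le\frac{K|\mathcal G|}{c_1}\sum_j\mathbf P(\mathcal B_j)\le C(\varepsilon)\,e^{-L}.$$
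Outside the exceptional events above, at least $m/10$ blocks are good. Hence
$$\mathbf P(\mathcal S\cap\mathcal N_s)\le\Big(10\varepsilon+o_L(1)+\frac{10\,C(\varepsilon)}{m}\Big)e^{-L}.$$
This proves (6.2). ∎

### 6.3. Proof of Theorem 6.1

We first show that, uniformly in $t$, the function $q=q_t$ satisfies
$$q(2x+1)\le C\Big(\sum_{\ell\ge0}e^{-10\ell}\,q(x-\ell-C_1)\Big)^2\tag{6.4}$$
for integers $x$ and a fixed integer $C_1$.

Raise the data to $M$ on the middle unit block of the window. Reveal the strong cluster above $M-1$ attached to the boundary of that block. By FKG and Lemma 5.3, at the cost of a constant factor we may assume that the cluster joins top to bottom.

Let $\ell_-$ and $\ell_+$ be the distances, rounded up and capped at $x$, to which it extends to the left and to the right. By (5.3) and the choice of $M$, a given pair of values has probability at most $Ce^{-10(\ell_-+\ell_+)}$.

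The domains to the left and right of the cluster are conditionally independent and have data at most $M$. The left one contains the half-strip $\{\operatorname{Re}z<x-\ell_-\}$. By Schwarz reflection and Koebe's theorem, its strip chart can be chosen within distance $1$ of the old chart on $\{\operatorname{Re}z<x-\ell_--C\}$. So it is crossed with probability at most $q(x-\ell_--C_1)$. The same holds on the right, which gives (6.4).

Now suppose $t_c>\lambda$, and let $\varepsilon$ be small. By Proposition 6.4 we can choose $L$ large, then $\delta>0$, then $\beta\in(1,2)$ close to $1$, so that
$$f(x):=e^{\beta x}q_{t_c-\delta}(x)\le\varepsilon\quad\text{for all integers }x\in[L,5L].$$

Let $z>5L$, and suppose this bound holds on $[L,z)$. Apply (6.4) with $x=\lfloor(z-1)/2\rfloor$. The terms with $\ell\le L$ have $f\le\varepsilon$, and all terms have $f\le e^{2L}$. Therefore
$$f(z)\le C\big(\varepsilon+e^{-6L}\big)^2\le\varepsilon .$$

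By induction, $q_{t_c-\delta}(x)\le\varepsilon e^{-\beta x}$ for all integers $x\ge L$. By (6.1), the level $t_c-\delta$ is subcritical, which is a contradiction. ∎

## 7. The Scaling Limits

### 7.1. Proof of Theorem 1.2

*The environment.* View the model from a uniform point of a macroscopic square in $D_n$. The bounds on means and variances hold uniformly in $\theta$. So every limit is a stationary gradient Gibbs measure for $V$ with $\mathbf E(\phi_x-\phi_0)^2=O(\log|x|)$.

Its ergodic components are phases, so it is the unique phase. Its extension by $\theta$ is ergodic, with $\theta$-marginal $\mathcal P$, say. Hence the empirical distributions of $\theta$ converge in probability to $\mathcal P$, and we may condition on an admissible sequence of environments.

The form $a$ is invariant under the symmetries of the square lattice, so no change of coordinates is needed. We divide the heights by $\sigma$. By Proposition 4.3, the field converges to a GFF $h$ with data $\pm\lambda$. Let $\eta$ be its level line. By Radó's theorem the rescaled inverse charts converge uniformly, so we may work in $\mathbb D$.

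*The trace.* Every vertex on the positive side of $\gamma_n$ lies on the boundary or is joined to its vicinity by a site path above $0$. By Theorem 6.1 and confinement, every Hausdorff limit of $\gamma_n$ lies in $A^+_{-\lambda-\varepsilon}$ for all $\varepsilon>0$. By symmetry it also lies in $A^-_{\lambda+\varepsilon}$. So it lies in
$$A^+_{-\lambda}\cap A^-_\lambda\subset\eta\cup\partial\mathbb D .$$

By Lemma 5.2(b), $\gamma_n$ does not run along either boundary arc. The limit is connected and contains both marked points, so it equals $\eta$.

*The parameterization.* Realize the convergence almost surely. Since $\eta$ is simple, uniform convergence can fail only if $\gamma_n$ travels backwards along a macroscopic piece of $\eta$.

Suppose this happens with positive probability. Then there are a fixed disc, first hit by $\gamma_n$ at a time $\tau_n$, and a fixed arc $J$ in the chart of $D_n\setminus\gamma_n[0,\tau_n]$, with the following property. With positive probability, $J$ lies in the interior of one side of the slit, and for every $\rho$ the rest of $\gamma_n$ eventually crosses the box of depth $\rho$ along $J$. We may assume it is the positive side. Then a site path below $0$ crosses the box.

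Reveal the heights along $\gamma_n[0,\tau_n]$. Next reveal the positive vertices joined to $J$ inside the box, together with their neighbours. The resulting data over the middle of $J$ are negative.

Finally reveal the strong clusters above a large level $M$ attached to the revealed vertices higher than $M$. By Lemma 5.2(a), with probability close to one they stay away from the middle of $J$. All data are now at most $M$.

Let $f$ average at depth about $\sqrt\rho$ above the middle of $J$. By monotonicity and Proposition 4.3, $\phi(f)\le\lambda/2$ with conditional probability tending to one as $\rho\to0$. But $h$ has boundary value $\lambda$ on this side of $\eta$, so $h(f)\to\lambda$ in probability. This contradiction completes the proof. ∎

### 7.2. Proof of Theorem 1.1

Fix a disc $U$ containing the image of $F$ and the support of $f_0$. Place the four-arc model on a much larger disc. We first treat this model, for arbitrary $V$ and $\mathcal P$, after the normalization of Section 4.2. The crossing heights are tight by Lemma 5.2(a).

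*Comparing two limits.* Let $(h,T^1)$ and $(h,T^2)$ be subsequential limits of the field and the crossing heights. They may come from different potentials and environments. Couple them in any way in which the fields agree.

Fix $s>s'$ and levels $u>u'$. The quads $Q_s$ and $Q_{s'}$ overlap like a plus sign. Choose a hooking function $g$ for them with $u+c>\lambda>u'+c$. Its positive corridors lead to the ends, and its negative corridors lead to the sides. Given $\varepsilon>0$, we can choose $g$ so that all teeth and networks are present in both models with probability at least $1-\varepsilon$.

Suppose they are present. If $T^1(Q_s)>u$, then after the shift a site path above $\lambda$ is joined to both ends. By Theorem 6.1, Lemma 6.2(b) applies for every $\delta>0$. By (3.2), the shift preserves events of vanishing probability. So $\mathcal L$ holds for $h+g$.

If $T^2(Q_{s'})<u'$, then after the shift a site path below $\lambda$ is joined to both sides. By the symmetric statement, $\mathcal L$ fails for $h+g$. Since $\varepsilon,u,u'$ were arbitrary,
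$$T^1(Q_s)\le T^2(Q_{s'})\quad\text{almost surely, whenever }s>s'.\tag{7.1}$$

Fix one subsequential limit, defined for all rational $s$, and extend it monotonically. Outside a countable set $N$, it is almost surely continuous at each fixed $s$. For $s\notin N$, (7.1) shows that every subsequential limit agrees with this one, in every coupling with the same $h$.

Taking conditionally independent copies given $h$, we see that the limit is a measurable function of $h$. This function is the same for all $V$ and $\mathcal P$.

*Locality.* The discrete crossing height depends only on the heights in $U$. By Proposition 4.3(i), the pair formed by its limit and $h|_U$ is independent of the zero-boundary part of $h$ outside $\overline U$. So the limit is a function of $h|_U$.

Apply (3.2) with shifts which are constant on $U$. It follows that $T(Q_s)-h(f_0)$ is a function of $h|_U$ modulo constants. We call this function $\mathcal T_s$.

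*Passing to a phase.* Let $\mathcal P$ be the law of $\theta$ in the given phase. The joint law of $(\theta,\nabla\phi)$ is the measure $\mathbf Q$ of Lemma 4.2, by the ergodic theorem. By that lemma, we may replace the phase by a zero-data model in a ball of sufficiently large radius with a random centre.

The environment is almost surely admissible at scale $n$, again by the ergodic theorem. So $\phi_n$ converges to the whole-plane GFF by Remark 4.4.

Subtract from $\phi$ the conditional mean of its $f_0$-average given the heights outside $n(2U)$. By Brascamp–Lieb, this field and the four-arc field in the same environment satisfy the hypotheses of Lemma 4.1 in $n(2U)$. Their laws on $nU$ are therefore contiguous.

The identity $T(Q_s)-h(f_0)=\mathcal T_s(h)$ holds in every subsequential limit of the four-arc model. By contiguity, the crossing heights of the phase are tight and the same identity holds in every subsequential limit of the phase. This proves the theorem. ∎
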